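\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathbb M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\rL}{\mathrm L}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\eps}{\varepsilon}
\renewcommand{\qedsymbol}{$\blacksquare$}

\begin{document}

\title[Approximation properties forced by lifting properties]{Approximation properties forced by lifting properties\\ of full group C$^*$-algebras}
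\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that lifting properties of a full group C$^*$-algebra force approximation properties of the group. If $C^*(\Gamma)$ has the local lifting property (LLP), then every amenable normal subgroup of $\Gamma$ carries a mean invariant under translations and under conjugation by $\Gamma$. This determines the LLP and the lifting property (LP) for every semidirect product with amenable kernel, in terms of the acting group and the action. It also shows that the LLP fails for every non-trivial wreath product by a non-amenable group, and for every property (T) group whose amenable radical is larger than its FC-center. For groups acting on trees with amenable stabilizers, we prove that the LLP, the LP and weak amenability with constant $1$ are equivalent, and that they imply the Haagerup property. Finally, if a group with the LP acts on a tree, then every subgroup with relative property (T) virtually has relative property (T) inside a vertex stabilizer.
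\end{abstract}

\maketitle

\section{Introduction and statement of main results}

A unital C$^*$-algebra has the {\it lifting property} (LP) if each of its unital completely positive (u.c.p.) maps into a quotient C$^*$-algebra has a u.c.p. lift. Kirchberg's {\it local lifting property} (LLP) \cite{Ki93} asks for such lifts only on finite dimensional operator systems. We say that a countable group $\Gamma$ has the (L)LP if $C^*(\Gamma)$ does. Amenable groups \cite{CE76} and free groups \cite{Ki94} have the LP. Fournier-Facio and Willett \cite{FW26} recently added $3$-manifold groups, limit groups and Baumslag--Solitar groups, among others.

The first groups without the LP and without the LLP were found by Ozawa \cite{Oz04a} and Thom \cite{Th10}, respectively. Ioana, Spaas and Wiersma \cite{ISW20} then gave a general obstruction, which combines relative property (T) with the existence of small non-trivial $2$-cocycles. For the LLP it also requires these cocycles to have matricial models. Their basic example is $\Z^2\rtimes\mathrm{SL}_2(\Z)$. Very recently, Ioana \cite{Io26}, Roydor \cite{Ro26} and Ma \cite{Ma26} showed that $\F_2\times\F_2$ fails the LLP.

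These results do not say which property of a group the (L)LP expresses. We answer this for two large classes of groups by relating the (L)LP to weak amenability. Our first theorem applies to every countable group and needs no assumption of rigidity, cohomology or Connes embeddability.

\begin{main}\label{A}
Let $\Gamma$ be a countable group with the \emph{LLP} and let $A<\Gamma$ be an amenable normal subgroup.

Then there is a mean on $A$ that is invariant under left translation by $A$ and under conjugation by $\Gamma$.
\end{main}

Ozawa \cite{Oz12}, building on his work with Popa \cite{OP10}, obtained the same conclusion for weakly amenable groups. For split extensions, Theorem \ref{A} has a converse. Recall that $\Lambda<\Gamma$ is {\it co-amenable} if $\Gamma/\Lambda$ has a $\Gamma$-invariant mean.

\begin{mcor}\label{B}
Let a countable group $\Lambda$ act by automorphisms on a countable amenable group $A$.

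Then $A\rtimes\Lambda$ has the \emph{LLP} (respectively, the \emph{LP}) if and only if $\Lambda$ has the \emph{LLP} (respectively, the \emph{LP}) and $\Lambda$ is co-amenable in $A\rtimes\Lambda$.
\end{mcor}

\begin{mcor}\label{C}
The following countable groups fail the \emph{LLP}.
\begin{enumerate}
\item Every wreath product $H\wr\Lambda$ with $H$ non-trivial and $\Lambda$ non-amenable.
\item Every $A\rtimes\Lambda$ such that $A$ is infinite amenable and $(A\rtimes\Lambda,A)$ has relative property (T).
\item Every group with a normal subgroup $\Z^n$ on which it acts through a non-amenable subgroup of $\mathrm{GL}_n(\Z)$.
\item Every property (T) group with an amenable normal subgroup that contains an infinite conjugacy class of the group.
\end{enumerate}
\end{mcor}

Part (1) includes $(\Z/2\Z)\wr\F_2$. This group has the Haagerup property \cite{CSV12} and does not contain $\F_2\times\F_2$, so none of the results above applies to it. Part (2) removes all cohomological hypotheses from the treatment of semidirect products in \cite{ISW20}. By \cite{Sh99}, it covers $R^2\rtimes\mathrm{SL}_2(R)$ for every infinite finitely generated commutative unital ring $R$, including the rings of characteristic $2$ left out in \cite[Corollary B]{ISW20}. Part (4) covers the W$^*$-superrigid property (T) wreath-like products of \cite{CIOS23}.

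We next consider groups acting on trees, always without inversions. Here the (L)LP turns out to coincide with a classical approximation property. We write $\Lambda_{\cb}(\Gamma)=1$ if $\Gamma$ is weakly amenable with Cowling--Haagerup constant $1$. Equivalently, $C^*_r(\Gamma)$ has the completely contractive approximation property.

\begin{main}\label{D}
Let $\Gamma$ be a countable group acting on a tree with amenable vertex stabilizers. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ has the \emph{LLP}.
\item $\Gamma$ has the \emph{LP}.
\item $\Lambda_{\cb}(\Gamma)=1$.
\end{enumerate}
Moreover, these conditions imply that $\Gamma$ has the Haagerup property.
\end{main}

The proof also gives a criterion in terms of the graph of groups, see Proposition \ref{glue} and Example \ref{tubular}. Combining Theorem \ref{D} with \cite{Ca14,CV15}, we get:

\begin{mcor}\label{E}
There are two quasi-isometric finitely generated groups of which one has the \emph{LP} and the other fails the \emph{LLP}.
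\end{mcor}

In \cite[Question 1.9]{FW26} it is asked whether a group with the (L)LP can have relative property (T) with respect to an infinite subgroup. Corollary \ref{C}(2) and Theorem \ref{D} exclude two sources of examples. For the LP we can also treat non-amenable stabilizers.

\begin{main}\label{F}
Let $\Gamma$ be a countable group with the \emph{LP} acting on a tree. Let $\Sigma<\Gamma$ be a subgroup such that $(\Gamma,\Sigma)$ has relative property (T).

Then there are a vertex $v$ and a finite index subgroup $\Sigma_0<\Sigma$ fixing $v$ such that $(\Gamma_v,\Sigma_0)$ has relative property (T).
\end{main}

For example, if $N\rtimes\F_n$ has the LP and $(N\rtimes\F_n,N)$ has relative property (T), then $N$ itself has property (T).

Let $\mathcal T$ be the smallest class of countable groups that contains the groups with the Haagerup property, every group acting on a tree with vertex stabilizers in $\mathcal T$, and every group having a normal subgroup in $\mathcal T$ with amenable quotient.

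\begin{mcor}\label{G}
If $\Gamma\in\mathcal T$ has relative property (T) with respect to an infinite subgroup, then $\Gamma$ fails the \emph{LP}.
\end{mcor}

\begin{remark}
We do not settle whether every infinite property (T) group fails the (L)LP, see \cite{Pi23,FW26}. Our results apply to such a group only through its subgroups of the kinds described above. Note also that amenability cannot be dropped from Theorem \ref{D}. Indeed, $\F_2\times\F_2$ acts on a tree with free stabilizers and has $\Lambda_{\cb}=1$.
\end{remark}

\subsection*{Outline of the proofs of Theorems \ref{A} and \ref{D}}
As in \cite{ISW20}, we apply the (L)LP to maps into tracial ultraproducts. The difference is that our target algebras are graded by $\Gamma$ and have good approximation properties. The lifts can be taken to respect the grading, and they then transport these properties back to $\Gamma$.

Let $\Gamma$ be as in Theorem \ref{D}. There is a natural surjection $q:\tG\to\Gamma$, where $\tG$ is a free product of amenable groups. It need not split. However, averaging the stable letters over F\o lner sets of the edge groups gives a homomorphism $\Gamma\to\cU(\rL(\tG)^\omega)$ that sends $g$ to an element supported on $q^{-1}(g)$. The LLP turns this into trace preserving u.c.p. maps $\Phi:\rL(\Gamma)\to\rL(\tG)$. If $m_\varphi$ is a finitely supported multiplier on $\tG$, then $\Phi^*m_\varphi\Phi$ is one on $\Gamma$. This proves $(1)\Rightarrow(3)$. For $(3)\Rightarrow(2)$, we glue regular representations of the vertex groups and use Fell absorption to write down lifts.

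If $\Gamma/A$ is free, then Theorem \ref{A} follows from Theorem \ref{D} and \cite{Oz12}. In general, $\Gamma/A$ need not contain a free subgroup, and the lack of an invariant mean need not be visible on one. We therefore construct an invariant random forest on $\Gamma/A$ along which it is visible, and carry out the argument along this forest.

Several ingredients have precedents. The asymptotic splitting is closely related to Popa's work on approximate vanishing cohomology \cite{Po21}, and to \cite{CJ85,BDJ08}. Asymptotic homomorphisms into the algebras of covering groups appear in \cite[Theorem G]{ISW20}. The passage from multipliers to almost invariant states is that of \cite{OP10,Oz12}. The use of percolation as a substitute for free subgroups comes from Gaboriau and Lyons \cite{GL09}, see also \cite{PS00}. Theorem \ref{F} uses the deformation/rigidity theory of amalgamated free products \cite{IPP08}.

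\subsection*{Organization of the paper}
Section 2 collects facts about lifting properties and multipliers, and develops the graded lifting method. Theorem \ref{A} is proved in Section 3 and its corollaries in Section 4. Sections 5 and 6 treat actions on trees.

\section{Preliminaries}

All groups are countable, and $\omega$ is a free ultrafilter on $\N$. We write $u_g$ for the canonical unitaries in group algebras and crossed products. A separable tracial von Neumann algebra is {\it embeddable} if it embeds into the ultrapower of the hyperfinite II$_1$ factor. By \cite[Corollary 4.5]{BDJ08}, embeddability is preserved under free products with amalgamation over a hyperfinite subalgebra. It is also preserved under increasing unions.

\subsection{Lifting properties}
We use the following known facts.
\begin{enumerate}
\item[(L1)] Let $M_n$ be separable tracial von Neumann algebras. Assume that $\Gamma$ has the LP, or that $\Gamma$ has the LLP and every $M_n$ is embeddable. Then every u.c.p. map from $C^*(\Gamma)$ to the tracial ultraproduct $\prod_\omega M_n$ is represented by a sequence of u.c.p. maps $C^*(\Gamma)\to M_n$. The second case is due to Kirchberg, see \cite[Corollaries 3.12 and 6.2, Proposition 4.1]{Oz04b} and \cite[Section 2.2]{ISW20}.
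\item[(L2)] The liftable u.c.p. maps on a separable operator system form a point-norm closed set \cite[Theorem 6]{Ar77}. Hence $\Gamma$ has the (L)LP if the identity of $C^*(\Gamma)$ is a point-norm limit of maps that factor, via u.c.p. maps, through C$^*$-algebras with the (L)LP.
\item[(L3)] The (L)LP passes to subgroups, and from $C$ to $\M_n(\C)\otimes C$. Countable free products of amenable groups have the LP \cite{CE76,Bo97}.
\end{enumerate}

\subsection{Multipliers}
We refer to \cite[Appendix D]{BO08}. A kernel $k:\Gamma\times\Gamma\to\C$ is a Schur multiplier of norm at most $1$ if and only if $k(g,h)=\langle\xi(h),\eta(g)\rangle$ for two maps $\xi,\eta$ into the unit ball of a Hilbert space. For $\varphi:\Gamma\to\C$, let $\|\varphi\|_{\cb}$ be the Schur norm of $(g,h)\mapsto\varphi(g^{-1}h)$. If it is finite, then $m_\varphi(bu_g)=\varphi(g)bu_g$ defines a normal map of completely bounded norm at most $\|\varphi\|_{\cb}$ on every tracial crossed product $B\rtimes\Gamma$.

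The condition $\Lambda_{\cb}(\Gamma)=1$ means that there are finitely supported functions $\varphi_n$ with $\|\varphi_n\|_{\cb}\leq1$ and $\varphi_n\to1$ pointwise. Countable free products of amenable groups satisfy this condition \cite{BP93} and have the Haagerup property \cite{CCJJV01}.

Let $A$ be a group and let $f=\tau(d\,\cdot)$ be a normal functional on $\rL(A)$. Put
$$|f|=\tau(|d|\,\cdot)\qquad\text{and}\qquad\zeta(f)=|d|^{1/2}\in\ell^2(A).$$
Then $\langle u_a\zeta(f),\zeta(f)\rangle=|f|(u_a)$, and $\zeta$ is equivariant for automorphisms of $A$. The Powers--St\o rmer inequality states that
\begin{equation}\label{PS}
\|\zeta(f)-\zeta(f')\|^2\leq\big\||f|-|f'|\big\|.
\end{equation}
The next lemma is a form of an argument from \cite{OP10,Oz12}.

\begin{lemma}\label{states}
Let $A<\Gamma$ be amenable. Let $k$ be a Schur multiplier on $\Gamma$ of norm at most $1$ with $k(ag,ah)=k(g,h)$ for all $a\in A$ and $g,h\in\Gamma$. Assume that $a\mapsto k(g,ag)$ is finitely supported for every $g$, and define $f_g\in\rL(A)_*$ by $f_g(u_a)=k(g,ag)$.

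Then $\|f_g\|\leq1$. If $|k-1|\leq\eps$ on $\{g,h\}\times\{g,h\}$, then
$$\big\|f_g-|f_g|\big\|\leq\sqrt{2\eps}\qquad\text{and}\qquad\|f_g-f_h\|\leq4\sqrt{2\eps}.$$
\end{lemma}

\begin{proof}
Write $k(g,h)=\langle\xi(h),\eta(g)\rangle$ as above. The Gram matrix of all these vectors is a positive definite kernel on $\Gamma\sqcup\Gamma$. Averaging it with an invariant mean on $A$ does not change $k$. So we may assume that $\xi(ag)=\pi(a)\xi(g)$ and $\eta(ag)=\pi(a)\eta(g)$ for a unitary representation $\pi$ of $A$. Thus $f_g(u_a)=\langle\pi(a)\xi(g),\eta(g)\rangle$. The norm of a normal functional on $\rL(A)$ equals its norm on $C^*(A)$, so $\|f_g\|\leq1$.

The hypothesis on $k$ gives $\|\xi(s)-\eta(t)\|\leq\sqrt{2\eps}$ for $s,t\in\{g,h\}$. Therefore
$$\|f_g-f_h\|\leq\|\xi(g)-\xi(h)\|+\|\eta(g)-\eta(h)\|\leq4\sqrt{2\eps}.$$
Finally, write $f_g=|f_g|(\,\cdot\,v)$ with $v$ a partial isometry. By the Cauchy--Schwarz inequality, $\|f_g-|f_g|\|^2\leq|f_g|((v-1)^*(v-1))\leq2-2\Re f_g(1)\leq2\eps$.
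\end{proof}

\subsection{A consequence of the (L)LP for graded algebras}
A {\it $\Gamma$-grading} of a tracial von Neumann algebra $(M,\tau)$ is a family of pairwise orthogonal subspaces $(M_g)_{g\in\Gamma}$ with weakly dense span, such that $1\in M_e$, $M_gM_h\subset M_{gh}$ and $M_g^*=M_{g^{-1}}$. Elements of $M_g$ have {\it degree} $g$.

The formula $\delta(y)=y\otimes u_g$, for $y\in M_g$, extends to a trace preserving embedding $\delta:M\to M\bar\otimes\rL(\Gamma)$. The contraction $P_g(y)=(\mathrm{id}\otimes\tau)(\delta(y)(1\otimes u_g^*))$ is the orthogonal projection onto the closure of $M_g$. We always enlarge $M_g$ to $P_g(M)$.

An element $(y_n)$ of an ultraproduct of graded algebras has degree $g$ if $\lim_\omega\|y_n-P_g(y_n)\|_2=0$. Such elements form a $\|\cdot\|_2$-closed subspace, and degrees multiply.

\begin{proposition}\label{lift}
Let $M_n$, $n\in\N$, be separable $\Gamma$-graded tracial von Neumann algebras. Let $\theta:\Gamma\to\prod_\omega M_n$ be a positive definite map such that $\theta(e)=1$ and $\theta(g)$ has degree $g$ for all $g$. Assume that $\Gamma$ has the \emph{LP}, or that $\Gamma$ has the \emph{LLP} and every $M_n$ is embeddable.

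Then there are normal trace preserving u.c.p. maps $\Phi_n:\rL(\Gamma)\to M_n$ such that $\Phi_n(u_g)$ has degree $g$ and $\theta(g)=(\Phi_n(u_g))_n$ for all $g$.

Suppose moreover that $B\subset M_n$ is a von Neumann subalgebra of degree $e$, with a trace preserving action $\sigma$ of $\Gamma$ such that $yb=\sigma_g(b)y$ whenever $b\in B$ and $y\in M_n$ has degree $g$. Then $\Phi_n$ extends to a normal trace preserving u.c.p. map on $B\rtimes\Gamma$ with $\Phi_n(bu_g)=b\Phi_n(u_g)$.
\end{proposition}

\begin{proof}
By (L1), $\theta$ is represented by u.c.p. maps $\Psi_n:C^*(\Gamma)\to M_n$. It is also represented by the maps $\phi_n(g)=P_g(\Psi_n(u_g))$. Fix $n$ and drop it from the notation. Taking inner products with homogeneous elements shows that
$$\delta(\phi(g))=E_{\delta(M)}(\Psi(u_g)\otimes u_g).$$
Hence $\phi$ is positive definite.

We prove both assertions together, taking $B=\C$ for the first. Let $\cH$ be the Hilbert space obtained from $\C\Gamma\otimes M$ and the form $\langle g\otimes y,h\otimes z\rangle=\tau(z^*\phi(h^{-1}g)y)$. It is a right $M$-module. The relation $\phi(g)b=\sigma_g(b)\phi(g)$ shows that
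$$u_h(g\otimes y)=hg\otimes y,\qquad b(g\otimes y)=g\otimes\sigma_{g^{-1}}(b)y$$
define a covariant representation of $(B,\Gamma)$, which commutes with $M$.

The vector $\xi=e\otimes1$ is cyclic for the two actions together. It satisfies $\langle bu_g\xi,\xi\rangle=\tau(b\phi(g))=\delta_{g,e}\tau(b)$. So the covariant representation extends to a normal representation of $B\rtimes\Gamma$. Its compression to $\overline{\xi M}\cong\rL^2(M)$ is the required map.
\end{proof}

Let $q:\tG\to\Gamma$ be a homomorphism. Let $\Gamma\curvearrowright(X,\mu)$ be a probability measure preserving (p.m.p.) action, and put $B=\rL^\infty(X)$ and $\sigma_g(b)(x)=b(g^{-1}x)$. Then $\tG$ acts on $B$ through $q$. We grade $B\rtimes\tG$ by giving $bu_s$ the degree $q(s)$.

\begin{lemma}\label{push}
Let $\Phi:B\rtimes\Gamma\to B\rtimes\tG$ be a normal trace preserving u.c.p. map that fixes $B$ and preserves degrees. Let $\varphi:\tG\to\C$ satisfy $\|\varphi\|_{\cb}\leq1$, and put
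$$\psi_g=E_B\big(m_\varphi(\Phi(u_g))\Phi(u_g)^*\big)\in B.$$
Then $|\psi_g|\leq\sup_{s\in q^{-1}(g)}|\varphi(s)|$, where $\sup\emptyset=0$. For almost every $x\in X$, the kernel $k_x(g,h)=\psi_{g^{-1}h}(g^{-1}x)$ is a Schur multiplier of norm at most $1$. It is positive definite if $\varphi$ is.
\end{lemma}

\begin{proof}
Write $\Phi(u_g)=\sum_{s\in q^{-1}(g)}b_su_s$. Then $\sum_s|b_s|^2\leq1$ and $\psi_g=\sum_s\varphi(s)|b_s|^2$, which gives the first claim.

The adjoint $\Phi^*$ of $\Phi$ with respect to the traces is u.c.p., so $S=\Phi^*m_\varphi\Phi$ is completely contractive. Since $\Phi$ preserves degrees, $\langle S(u_g),bu_h\rangle=\delta_{g,h}\tau(\psi_gb^*)$. That is, $S(u_g)=\psi_gu_g$. For a finite scalar matrix $z=[z_{g,h}]$ indexed by elements of $\Gamma$, the matrix $[z_{g,h}u_g^*u_h]$ has norm $\|z\|$. Its image under $S$ is
$$[z_{g,h}\,u_g^*\,\sigma_g(\psi_{g^{-1}h})\,u_h],$$
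whose norm is the essential supremum of $\|[z_{g,h}k_x(g,h)]\|$. Letting $z$ range over a countable dense set proves the second claim. If $\varphi$ is positive definite, then $S$ is completely positive, and we take $z_{g,h}=1$.
\end{proof}

\subsection{Asymptotic splittings of HNN extensions}\label{ssec:HNN}
Let $H$ be a group and let $(A_i)_{i\in I}$ be a countable family of amenable groups, with injective homomorphisms $\alpha_i,\beta_i:A_i\to H$. Define
\begin{equation}\label{HNN}
\begin{aligned}
\Gamma'&=\langle H,\ t_i\ (i\in I)\mid t_i\alpha_i(a)t_i^{-1}=\beta_i(a),\ a\in A_i\rangle,\\
\tG&=H*\F(t_{i,j}: i\in I,\ j\in\N).
\end{aligned}
\end{equation}
Let $\tG\to\Gamma'$ be the homomorphism that fixes $H$ and sends $t_{i,j}$ to $t_i$. It gives a $\Gamma'$-grading of $\rL(\tG)$.

\begin{lemma}\label{split}
There is a homomorphism $W:\Gamma'\to\cU(\rL(\tG)^\omega)$ such that $W(y)$ has degree $y$ for every $y\in\Gamma'$.
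\end{lemma}

\begin{proof}
Fix $i\in I$. The elements $\beta_i(a)t_{i,j}\alpha_i(a)^{-1}$, for $a\in A_i$ and $j\in\N$, freely generate a free group, because no letter $t_{i,j}^{\pm1}$ cancels in a reduced word in them. All of them map to $t_i$. Let $(F_n)$ be a left F\o lner sequence of $A_i$ and put
$$c_n=\frac1{\sqrt{n|F_n|}}\sum_{j=1}^n\sum_{a\in F_n}u_{\beta_i(a)t_{i,j}\alpha_i(a)^{-1}}.$$
Then $\|c_n\|\leq2$ by \cite{AO76}. By the free central limit theorem \cite{VDN92}, $c=(c_n)\in\rL(\tG)^\omega$ is circular. In particular, $c$ has trivial kernel, so its polar part $v_i$ is unitary. Since $v_i=\lim_{\eps\to0}c(\eps+c^*c)^{-1/2}$ in $\|\cdot\|_2$, it has degree $t_i$.

For $a\in A_i$ we have
$$\|u_{\beta_i(a)}c_nu_{\alpha_i(a)}^*-c_n\|_2^2=|aF_n\triangle F_n|/|F_n|\to0.$$
By uniqueness of the polar decomposition, $u_{\beta_i(a)}v_iu_{\alpha_i(a)}^*=v_i$. We can therefore define $W(h)=u_h$ for $h\in H$, and $W(t_i)=v_i$.
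\end{proof}

\section{Proof of Theorem \ref{A}}

\subsection{A random forest that detects spectral gap}
Let $G\to Q$, $g\mapsto\bar g$, be a surjective homomorphism, and let $g_1,\dots,g_m\in G$. Consider the graph $\mathcal G$ with vertex set $Q$ and an edge $(z,i)$ from $z$ to $z\bar g_i$ for all $z\in Q$ and $1\leq i\leq m$. Loops and multiple edges are allowed, and $Q$ acts on $\mathcal G$ by left translation. A word in the letters $t_1^{\pm1},\dots,t_m^{\pm1}$ labels a unique path starting at $e$, and reduced words label the non-backtracking paths.

An {\it invariant random forest} consists of a p.m.p. action $Q\curvearrowright(X,\mu)$ and an equivariant measurable map $x\mapsto\mathcal F_x$ into the acyclic sets of edges of $\mathcal G$. We put $X_i=\{x\mid(e,i)\in\mathcal F_x\}$.

\begin{lemma}\label{forest}
Assume that $Q$ is non-amenable and that $G$ acts on a countable set $J$ without an invariant mean. Let $\kappa$ be the representation of $G$ on $\ell^2(J)$.

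Then there are $g_1,\dots,g_m\in G$ and an invariant random forest such that the operators
$$(V_i\zeta)(x)={\bf 1}_{X_i}(x)\,\kappa(g_i)\zeta(\bar g_i^{-1}x)$$
on $\rL^2(X,\ell^2(J))$ satisfy
$$\Big\|\sum_{i=1}^m(V_i+V_i^*)\Big\|<2\sum_{i=1}^m\mu(X_i).$$
\end{lemma}

\begin{proof}
The representation $\pi=\kappa\oplus\lambda_Q$ of $G$ has no almost invariant vectors. So there is a finite symmetric set $S\ni e$ with $\|\sum_{s\in S}\pi(s)\|<|S|$. Listing all products of a large fixed number of elements of $S$, with repetitions, we obtain $g_1,\dots,g_m$ such that
$$m\geq100\qquad\text{and}\qquad\Big\|\sum_{i=1}^m\pi(g_i)\Big\|\leq\frac m{400}.$$
Declare each edge of $\mathcal G$ open independently with probability $p=100/m$, and let $(X,\mu)$ be the resulting probability space. Let $\mathcal F_x$ consist of the open edges that lie on no open cycle and whose endpoints each meet at most $1600$ open edges. This is an invariant random forest.

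We first bound $\sum_i\mu(X_i)$ from below. Let $N_k(i)$ be the number of paths of length $k$ from $e$ to $\bar g_i$. The norm estimate for $\lambda_Q$ gives $\sum_iN_k(i)\leq(m/200)^k\,m/400$. Condition on the edge $(e,i)$ being open. The probability that it lies on an open cycle is at most $\sum_{k\geq0}p^kN_k(i)$. The average of this bound over $i$ is at most $\frac1{400}\sum_{k\geq0}2^{-k}=\frac1{200}$. At either endpoint, the expected number of other open edges is at most $2mp=200$. By Markov's inequality, the degree condition fails with probability at most $1/4$. Hence
\begin{equation}\label{lower}
2\sum_{i=1}^m\mu(X_i)\geq2mp\Big(1-\frac1{200}-\frac14\Big)>100.
\end{equation}

Next put $T=\sum_i(V_i+V_i^*)$ and fix $j\in J$. For a reduced word $w$, let $g_w\in G$ be its value under $t_i\mapsto g_i$. Let $L_n(w,x)$ be the number of words of length $n$ that reduce to $w$ and label a path in $\mathcal F_x$. Expanding $T^n$ gives
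$$\langle T^n(1\otimes\delta_j),1\otimes\delta_j\rangle=\sum_w\langle\kappa(g_w)\delta_j,\delta_j\rangle\int_XL_n(w,x)\,\mathrm d\mu(x).$$

Let $w$ have length $k\leq n$. If $L_n(w,x)\neq0$, then $w$ labels a path in $\mathcal F_x$, and this path has $k$ distinct edges. This happens with probability at most $p^k$. A walk of length $n$ in a tree, between given vertices at distance $k$, makes $(n-k)/2$ steps away from its target. Each of the other steps is forced once the order of the two kinds of steps is chosen. Thus
$$L_n(w,x)\leq2^n1600^{(n-k)/2}=80^n\,40^{-k}.$$
The matrix entries of $\kappa$ are non-negative, so adding the non-reduced words shows that $\sum_{|w|=k}\langle\kappa(g_w)\delta_j,\delta_j\rangle\leq(m/200)^k$. Altogether,
$$\langle T^n(1\otimes\delta_j),1\otimes\delta_j\rangle\leq80^n\sum_{k\geq0}80^{-k}\leq2\cdot80^n.$$

Since $T$ preserves positivity, the same bound holds for $|\langle T^n(b\otimes\delta_j),b\otimes\delta_j\rangle|$ whenever $\|b\|_\infty\leq1$. Hence all the vectors $b\otimes\delta_j$ lie in the spectral subspace of $T$ for $[-80,80]$. They have dense span, so $\|T\|\leq80$. Together with \eqref{lower}, this proves the lemma.
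\end{proof}

\subsection{Proof of Theorem \ref{A}}
Let $G=A\rtimes\Gamma$, where $\Gamma$ acts by conjugation, and let $G$ act on $A$ by $(a,\gamma)\cdot a'=a\gamma a'\gamma^{-1}$. Suppose that this action has no invariant mean. Then $G$ is non-amenable, and so is $Q=\Gamma/A$. Apply Lemma \ref{forest} with $J=A$ and the homomorphism $(a,\gamma)\mapsto\bar\gamma=\gamma A$. Write $g_i=(a_i,\gamma_i)$.

We let $\Gamma$ act on $X$ through $Q$, and put $B=\rL^\infty(X)$. For $g\in\Gamma$, let $r_g\in B$ be the indicator of the event that $e$ and $\bar g$ lie in the same component of $\mathcal F_x$. Thus $r_a=1$ for $a\in A$, and $r_{\gamma_i}=1$ on $X_i$.

\medskip\noindent{\it Step 1: a positive definite map.}
In \eqref{HNN}, take $I=\{1,\dots,m\}$, $H=A_i=A$, $\alpha_i=\mathrm{id}$ and $\beta_i(a)=\gamma_ia\gamma_i^{-1}$. Then $\Gamma'=A\rtimes\F_m$ and $\tG=A*\F_\infty$. Let $q':\Gamma'\to\Gamma$ fix $A$ and send $t_i$ to $\gamma_i$. Let $q:\tG\to\Gamma$ be the resulting composition.

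Put $M=B\rtimes\tG$, with its $\Gamma$-grading. This is a free product of hyperfinite algebras amalgamated over $B$, so it is embeddable. View the homomorphism $W$ of Lemma \ref{split} as taking values in $M^\omega$. Then $W(y)$ has degree $q'(y)$, and so $W(y)b=\sigma_{q'(y)}(b)W(y)$ for $b\in B$.

Write $y\in\Gamma'$ as $y=aw$ with $a\in A$ and $w\in\F_m$ reduced. Let $p_y\in B$ be the indicator of the event that the path labeled by $w$ lies in $\mathcal F_x$. The elements $y$ with $q'(y)=g$ correspond bijectively to the non-backtracking paths from $e$ to $\bar g$. At most one of these paths lies in a given forest. So the corresponding projections $p_y$ are pairwise orthogonal, with sum $r_g$. We can therefore define a partial isometry of degree $g$ by
$$\theta(g)=\sum_{q'(y)=g}p_yW(y)\in M^\omega.$$
Clearly $\theta(e)=1$. If $q'(y)=g$, then reversing and concatenating paths gives $\sigma_{g^{-1}}(p_y)=p_{y^{-1}}$ and $p_y\sigma_g(p_{y'})=p_yp_{yy'}$. It follows that
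\begin{equation}\label{partial}
\theta(g)^*=\theta(g^{-1}),\qquad\theta(g)\theta(h)=r_g\theta(gh),\qquad\theta(g)b=\sigma_g(b)\theta(g).
\end{equation}

Let $h_1,\dots,h_n\in\Gamma$. Let $b_j\in B$ be the indicator of the event that no $\bar h_k$ with $k<j$ lies in the component of $\bar h_j$. Then $\sum_jb_j\sigma_{h_k}(r_{h_k^{-1}h_j})=1$ for each $k$. By \eqref{partial},
\begin{align*}
\sum_j\theta(h_j^{-1}h_k)^*\sigma_{h_j^{-1}}(b_j)\theta(h_j^{-1}h_l)
&=\sum_j\sigma_{h_k^{-1}}(b_j)\,r_{h_k^{-1}h_j}\,\theta(h_k^{-1}h_l)\\
&=\theta(h_k^{-1}h_l).
\end{align*}
Hence $\theta$ is positive definite.

\medskip\noindent{\it Step 2: multipliers.}
Since $\Gamma$ has the LLP, Proposition \ref{lift} gives maps $\Phi_n:B\rtimes\Gamma\to M$ representing $\theta$. As $\theta(g)\theta(g)^*=r_g$, we have
$$\lim_{n\to\omega}\|E_B(\Phi_n(u_g)\Phi_n(u_g)^*)-r_g\|_2=0.$$
Since $\Lambda_{\cb}(\tG)=1$, there are finitely supported functions $\varphi$ with $\|\varphi\|_{\cb}\leq1$ such that $m_\varphi$ tends to the identity of $M$ pointwise in $\|\cdot\|_2$.

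Choose first $n$ and then $\varphi$, apply Lemma \ref{push}, and pass to a subsequence. We obtain functions $\psi^l_g\in B$, for $l\in\N$ and $g\in\Gamma$, with the following properties.
\begin{enumerate}
\item[(a)] For each $l$, we have $\psi^l_g=0$ for all but finitely many $g$.
\item[(b)] For almost every $x$, the kernel $k^l_x(g,h)=\psi^l_{g^{-1}h}(g^{-1}x)$ has Schur norm at most $1$.
\item[(c)] For each $g$, we have $\psi^l_g\to r_g$ almost everywhere.
\end{enumerate}

\medskip\noindent{\it Step 3: almost invariant vectors along the forest.}
Since $A$ acts trivially on $X$, Lemma \ref{states} applies to $k^l_x$. Let $f^l_{x,g}\in\rL(A)_*$ be the associated functionals, and put $\zeta_l(x)=\zeta(f^l_{x,e})$. This is a measurable function from $X$ to the unit ball of $\ell^2(A)$. We have $f^l_{x,g}(u_a)=\psi^l_{g^{-1}ag}(g^{-1}x)=f^l_{g^{-1}x,e}(u_{g^{-1}ag})$, and therefore
$$\zeta(f^l_{x,g})=\kappa(e,g)\zeta_l(g^{-1}x).$$

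By (c), $f^l_{x,e}(u_a)\to1$ for all $a\in A$ and almost every $x$. By Lemma \ref{states}, the same holds for $|f^l_{x,e}|$. Hence
$$\|\zeta_l(x)\|\to1\qquad\text{and}\qquad\|\kappa(a,e)\zeta_l(x)-\zeta_l(x)\|\to0.$$
For almost every $x\in X_i$, property (c) also shows that $k^l_x\to1$ on $\{e,\gamma_i\}\times\{e,\gamma_i\}$. Lemma \ref{states} and \eqref{PS} then give
$$\|\kappa(e,\gamma_i)\zeta_l(\gamma_i^{-1}x)-\zeta_l(x)\|\to0.$$
Since $\kappa(g_i)=\kappa(a_i,e)\kappa(e,\gamma_i)$, dominated convergence yields $\langle V_i\zeta_l,\zeta_l\rangle\to\mu(X_i)$. As $\|\zeta_l\|\leq1$, this contradicts Lemma \ref{forest}.\hfill$\blacksquare$

\section{Proofs of Corollaries \ref{B} and \ref{C}}

\subsection{Proof of Corollary \ref{B}}
Put $\Gamma=A\rtimes\Lambda$ and identify $\Gamma/\Lambda$ with $A$. If $\Gamma$ has the (L)LP, then so does $\Lambda$ by (L3), and Theorem \ref{A} gives a $\Gamma$-invariant mean on $\Gamma/\Lambda$.

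The converse is the usual F\o lner argument. Let $g\mapsto\bar g$ be the quotient map onto $\Lambda$, and let $F\subset A=\Gamma/\Lambda$ be finite and non-empty. Define u.c.p. maps $C^*(\Gamma)\to\M_F(\C)\otimes C^*(\Lambda)\to C^*(\Gamma)$ by
$$u_g\mapsto\sum_{a\in F\cap g^{-1}\cdot F}e_{g\cdot a,a}\otimes u_{\bar g}\qquad\text{and}\qquad e_{a',a}\otimes y\mapsto\frac1{|F|}u_{a'}yu_a^*.$$
Their composition multiplies $u_g$ by $|F\cap g^{-1}\cdot F|/|F|$. Along a F\o lner sequence for $\Gamma\curvearrowright\Gamma/\Lambda$, it converges to the identity. Now apply (L2) and (L3).\hfill$\blacksquare$

\subsection{Proof of Corollary \ref{C}}
In each case, suppose that the group has the LLP and apply Theorem \ref{A}.

(1) By (L3), we may assume that $H$ is cyclic. Then $A=\bigoplus_\Lambda H$ is infinite abelian, so the mean vanishes on $\{e\}$. The group $\Lambda$ acts on $A\setminus\{e\}$ with finite stabilizers and preserves this mean. Hence $\Lambda$ is amenable, a contradiction.

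(2) The representation of $A\rtimes\Lambda$ on $\ell^2(A)$ has almost invariant vectors. It has no non-zero $A$-invariant vector, which contradicts relative property (T).

(3) A translation invariant mean on $\Z^n$ vanishes on every subgroup of infinite index. Its $n$-fold iterated product is therefore concentrated on the linearly independent $n$-tuples. The image of the group in $\mathrm{GL}_n(\Z)$ acts freely on these tuples and preserves the product mean. So this image is amenable, a contradiction.

(4) Let $A$ be the amenable normal subgroup. There are unit vectors $\xi_n\in\ell^2(A)$ that are almost invariant under translation and conjugation. By property (T), we may assume that they are exactly invariant under conjugation. They are then supported on the subgroup $A_0<A$ of elements with finite conjugacy class in the ambient group. For $a\in A\setminus A_0$ we get $u_a\xi_n\perp\xi_n$, a contradiction.\hfill$\blacksquare$

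\section{Proofs of Theorem \ref{D} and Corollary \ref{E}}

Let $\Gamma$ be as in Theorem \ref{D}. Replacing the tree by the convex hull of an orbit, we may assume that it is countable. Then $\Gamma$ is the fundamental group of a countable graph of amenable groups \cite{Se80}. Denote the vertex groups by $(\Gamma_v)_{v\in V}$, the edge groups by $(A_i)_{i\in I}$, and the edge embeddings by $\alpha_i:A_i\to\Gamma_{i^-}$ and $\beta_i:A_i\to\Gamma_{i^+}$.

Let $H$ be the free product of the groups $\Gamma_v$, and define $\Gamma'$ and $\tG$ by \eqref{HNN}. The group $\Gamma$ is obtained from $\Gamma'$ by killing the letters $t_i$ of a spanning tree. By \cite[Chapter I, Proposition 20]{Se80}, the quotient map $q':\Gamma'\to\Gamma$ has a homomorphic section $\iota:\Gamma\to\Gamma'$. Let $q:\tG\to\Gamma$ be the composition of $\tG\to\Gamma'$ with $q'$. Note that $\tG$ is a countable free product of amenable groups.

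\subsection{A sufficient condition for the LP}

\begin{proposition}\label{glue}
Assume that there are normal states $f_{v,n}$ on $\rL(\Gamma_v)$ such that, as $n\to\infty$,
\begin{enumerate}
\item $f_{v,n}(u_g)\to1$ for all $v\in V$ and $g\in\Gamma_v$, and
\item $\|f_{i^-,n}\circ\alpha_i-f_{i^+,n}\circ\beta_i\|\to0$ in $\rL(A_i)_*$, for all $i\in I$.
\end{enumerate}
Then $\Gamma$ has the \emph{LP}.
\end{proposition}

\begin{proof}
Fix $n$, and fix a unit vector $\xi$ in a separable infinite dimensional Hilbert space $\cH$. For each $v$, represent $\Gamma_v$ on $\cH$ as an infinite multiple of the regular representation, in such a way that $\xi$ corresponds to $\zeta(f_{v,n})\oplus0\oplus\cdots$. This defines a representation $\pi_n$ of $H$.

Let $i\in I$. The orthogonal complement of the cyclic subspace of $\xi$ for $\pi_n\circ\alpha_i$ is an infinite multiple of the regular representation of $A_i$. So the pair $(\pi_n\circ\alpha_i,\xi)$ is unitarily equivalent to
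$$\big(\lambda_{A_i}^{\oplus\infty},\ \zeta(f_{i^-,n}\circ\alpha_i)\oplus0\oplus\cdots\big).$$
The analogous statement holds for $\beta_i$. By \eqref{PS}, there is a unitary $U_i$ on $\cH$ such that $U_i\pi_n(\alpha_i(a))U_i^*=\pi_n(\beta_i(a))$ for $a\in A_i$, and
$$\|U_i\xi-\xi\|^2\leq\|f_{i^-,n}\circ\alpha_i-f_{i^+,n}\circ\beta_i\|.$$
Extend $\pi_n$ to $\Gamma'$ by $\pi_n(t_i)=U_i$. The hypotheses imply that $\|\pi_n(y)\xi-\xi\|\to0$ for every $y\in\Gamma'$.

Since $\pi_n\circ\alpha_i$ is a multiple of the regular representation, there are projections $(p_{i,a})_{a\in A_i}$ with sum $1$ such that $\pi_n(\alpha_i(b))p_{i,a}\pi_n(\alpha_i(b))^*=p_{i,ba}$. On the Hilbert module $\cH\otimes C^*(\tG)$, define unitaries
$$\rho_n(h)=\pi_n(h)\otimes u_h\quad(h\in H),\qquad\rho_n(t_i)=\sum_{a\in A_i}U_ip_{i,a}\otimes u_{\beta_i(a)t_{i,1}\alpha_i(a)^{-1}},$$
where the sum converges strictly. The substitution $a\mapsto ba$ shows that
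$$\rho_n(\beta_i(b))\rho_n(t_i)\rho_n(\alpha_i(b))^*=\rho_n(t_i).$$
So $\rho_n$ is a representation of $\Gamma'$. Under the quotient map $q:C^*(\tG)\to C^*(\Gamma)$, the unitary $\rho_n(y)$ becomes $\pi_n(y)\otimes u_{q'(y)}$, since this is true for the generators.

Compressing $\rho_n\circ\iota$ by the vector $\xi\otimes1$ gives a u.c.p. map $\Psi_n:C^*(\Gamma)\to C^*(\tG)$ with
$$q(\Psi_n(u_g))=\langle\pi_n(\iota(g))\xi,\xi\rangle\,u_g\to u_g.$$
By (L2) and (L3), $\Gamma$ has the LP.
\end{proof}

\subsection{Proof of Theorem \ref{D}}
The implication $(2)\Rightarrow(1)$ is trivial.

Assume (1). The algebra $\rL(\tG)$ is embeddable, and it is $\Gamma$-graded via $q$. Apply Proposition \ref{lift} to $\theta=W\circ\iota$, with $W$ as in Lemma \ref{split}. We get degree preserving maps $\Phi_n:\rL(\Gamma)\to\rL(\tG)$ with $\lim_\omega\|\Phi_n(u_g)\|_2=1$ for all $g$. For $\varphi:\tG\to\C$ with $\|\varphi\|_{\cb}\leq1$, put
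$$\psi(g)=\langle m_\varphi(\Phi_n(u_g)),\Phi_n(u_g)\rangle.$$
Lemma \ref{push}, with $B=\C$, shows that $\|\psi\|_{\cb}\leq1$. It also shows that $\psi$ is finitely supported, vanishes at infinity, or is positive definite whenever $\varphi$ has the corresponding property. As $\varphi\to1$ pointwise, $\psi(g)\to\|\Phi_n(u_g)\|_2^2$. Since $\tG$ has $\Lambda_{\cb}=1$ and the Haagerup property, so does $\Gamma$. This proves (3) and the last assertion.

Assume (3), and let $\varphi_n\to1$ be finitely supported with $\|\varphi_n\|_{\cb}\leq1$ and $\varphi_n(e)\neq0$. We apply Lemma \ref{states} to the kernels $\varphi_n(g^{-1}h)$.

First take $A=\Gamma_v$. The restriction of $\varphi_n$ to $\Gamma_v$ is a normal functional on $\rL(\Gamma_v)$. Let $f_{v,n}$ be its absolute value, normalized to be a state. The lemma gives $\|f_{v,n}-\varphi_n|_{\Gamma_v}\|\to0$.

Next take $A=\beta_i(A_i)$ and the two points $e$ and $t=q'(t_i)$. Since $t^{-1}\beta_i(a)t=\alpha_i(a)$, the lemma gives $\|\varphi_n\circ\beta_i-\varphi_n\circ\alpha_i\|\to0$ in $\rL(A_i)_*$. Thus the hypotheses of Proposition \ref{glue} hold, and (2) follows.\hfill$\blacksquare$

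\medskip
The proof shows that the hypothesis of Proposition \ref{glue} is also necessary for the LLP. It is often easy to check.

\begin{example}\label{tubular}
Suppose that the vertex groups are finitely generated free abelian and the edge groups are infinite cyclic, as for tubular groups. For $\Gamma_v=\Z^d$, identify $\rL(\Gamma_v)$ with $\rL^\infty(\R^d/\Z^d)$. Let $f_{v,n}$ be the law of $\exp(-s)Z$ modulo $\Z^d$, where $Z$ is a standard Gaussian vector and $s$ is independent and uniform on $[n,2n]$.

The restriction of $f_{v,n}$ along an embedding $1\mapsto z\in\Z^d\setminus\{0\}$ is the law of $|z|\exp(-s)Z_1$ modulo $\Z$. This is within $2(\log|z|)/n$ in norm of a state that depends neither on $z$ nor on $d$. Hence all these groups have the LP.
\end{example}

\subsection{Proof of Corollary \ref{E}}
Carette \cite{Ca14} constructed two quasi-isometric generalized Baumslag--Solitar groups of rank $2$, exactly one of which has the Haagerup property. Both act on trees with abelian stabilizers. For generalized Baumslag--Solitar groups, the Haagerup property is equivalent to $\Lambda_{\cb}=1$ by \cite{CV15}. By Theorem \ref{D}, one of the two groups has the LP and the other fails the LLP.\hfill$\blacksquare$

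\section{Proofs of Theorem \ref{F} and Corollary \ref{G}}

Let $\Sigma,H<\Gamma$. We say that $\Sigma$ is {\it virtually rigid in} $H$ if some finite index subgroup of $\Sigma$ has a conjugate $\Sigma'<H$ such that $(H,\Sigma')$ has relative property (T).

\subsection{Two lemmas on relative property (T)}

\begin{lemma}\label{cnd}
Assume that $\Sigma$ is not virtually rigid in $H$. Then there is a conditionally negative definite function $\ell:H\to[0,\infty)$ with the following property. Put $\ell=\infty$ on $\Gamma\setminus H$. For every $t>0$, the GNS representation of the positive definite function $\exp(-t\ell)$ on $\Gamma$ has no non-zero $\Sigma$-invariant vector.
\end{lemma}

\begin{proof}
Consider the countably many groups $\Sigma_a=H\cap a\Sigma a^{-1}$, $a\in\Gamma$, that have finite index in $a\Sigma a^{-1}$. For each of them, $(H,\Sigma_a)$ fails relative property (T). So some conditionally negative definite function on $H$ is unbounded on $\Sigma_a$ \cite{Jo05}. Let $\ell$ be a convergent sum of positive multiples of these functions.

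Let $\pi$ be the GNS representation of $\exp(-t\ell)$ on $H$. Then $\pi(h)\to0$ weakly as $\ell(h)\to\infty$, so none of these groups $\Sigma_a$ fixes a non-zero vector. The representation in the statement is induced from $\pi$. A $\Sigma$-invariant vector in it is supported on the finite $\Sigma$-orbits in $\Gamma/H$, and each of its components is fixed by one of the groups $\Sigma_a$. Hence it is zero.
\end{proof}

\begin{lemma}\label{coamen}
Assume that $(\Gamma,\Sigma)$ has relative property (T). Let $H_n<\Gamma$ be subgroups such that $\bigoplus_n\ell^2(\Gamma/H_n)$ has almost invariant vectors. Then $\Sigma$ is virtually rigid in some $H_n$.
\end{lemma}

\begin{proof}
Otherwise, apply Lemma \ref{cnd} to each $H_n$ and take the direct sum of the resulting representations for $t=1,\frac12,\frac13,\dots$. This sum has no non-zero $\Sigma$-invariant vector. It weakly contains every $\ell^2(\Gamma/H_n)$, and hence the trivial representation. This is a contradiction.
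\end{proof}

\subsection{Amalgamated free products}
Let $M=M_1*_PM_2$ be a tracial amalgamated free product. For $0<t<1$, let $\Theta_t$ be the normal trace preserving u.c.p. map on $M$ that fixes $P$ and multiplies reduced words of length $k$ by $t^k$. We use the following theorem of Ioana, Peterson and Popa \cite{IPP08}, in the form of \cite[Theorem 5.4]{PV10}. Its conclusion is phrased by means of Popa's intertwining criterion \cite{Po06b}.

\begin{theorem}\label{IPP}
Let $p\in M$ be a projection and let $N\subset pMp$ be a von Neumann subalgebra. Assume that $\inf_{u\in\cU(N)}\langle\Theta_t(u),u\rangle>0$ for some $0<t<1$.

Then there is $i\in\{1,2\}$ for which no sequence $v_k\in\cU(N)$ satisfies $\|E_{M_i}(yv_kz)\|_2\to0$ for all $y,z\in M$.
\end{theorem}

\begin{proposition}\label{amalgam}
Assume that $\Gamma=\Gamma_1*_\Lambda\Gamma_2$ has the \emph{LP} and that $(\Gamma,\Sigma)$ has relative property (T). Then $\Sigma$ is virtually rigid in $\Gamma_1$ or in $\Gamma_2$.
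\end{proposition}

\begin{proof}
Suppose not, and let $\ell_1,\ell_2$ be given by Lemma \ref{cnd}. For a finite set $F\subset\Gamma$, the function
$$\Sigma\ni g\mapsto\sum_{i=1}^2\sum_{a,b\in F}\exp(-\ell_i(agb))$$
is a non-negative coefficient of a representation without non-zero invariant vectors. In such a representation, $0$ lies in the closed convex hull of every orbit. So the function has infimum $0$. We thus find $g_k\in\Sigma$ such that
\begin{equation}\label{escape}
\ell_i(ag_kb)\to\infty\quad\text{for all }a,b\in\Gamma\text{ and }i=1,2.
\end{equation}

\medskip\noindent{\it Step 1: graded algebras.}
Fix $n\in\N$ and $i\in\{1,2\}$. Let $(Z_g)_{g\in\Gamma_i}$ be a centered Gaussian process with $\mathbb E(Z_g-Z_h)^2=\ell_i(g^{-1}h)$. Let $U$ be independent of it and uniform on $[0,1]$. Partition $\Gamma_i$ according to the value of $\lfloor Z_g/n+U\rfloor$. The law of this partition is left invariant, and $e$ and $g$ lie in the same class with probability $\mathbb E(1-|Z_g-Z_e|/n)_+$. Placing independent copies on the left cosets of $\Gamma_i$ gives a $\Gamma$-invariant random partition of $\Gamma$.

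Let $\Gamma\curvearrowright(X,\mu)$ carry these two random partitions, taken independent, and put $B=\rL^\infty(X)$. Let $r^i_g\in B$ be the indicator of the event that $e$ and $g$ lie in the same class of the $i$-th partition. For $g\in\Gamma_i$ we have $\tau(r^i_g)\to1$ as $n\to\infty$. For fixed $n$, \eqref{escape} gives
\begin{equation}\label{small}
\tau(r^i_{ag_kb})\to0\quad\text{for all }a,b\in\Gamma.
\end{equation}

Let $M_i$ and $P$ be the weakly closed spans in $B\rtimes\Gamma$ of the sets $Br^i_gu_g$ and $Br^1_gr^2_gu_g$, $g\in\Gamma$, respectively. These are graded von Neumann subalgebras with $P\subset M_i$. Form the abstract amalgamated free product $M^{(n)}=M_1*_PM_2$.

The expectations $M_i\to P$ preserve degrees. So a product of homogeneous elements of $M_1\cup M_2$ with total degree $g$ is the sum of an element of $P$ of degree $g$ and of reduced words. Its trace vanishes if $g\neq e$. Hence $M^{(n)}$ is $\Gamma$-graded. If $y\in M^{(n)}$ has degree $g$, then $E_{M_i}(y)\in Br^i_gu_g$, and so
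\begin{equation}\label{expect}
\|E_{M_i}(y)\|_2\leq\|y\|\,\tau(r^i_g)^{1/2}.
\end{equation}

The maps $\Gamma_i\ni g\mapsto r^i_gu_g\in M_i$ define homomorphisms from $\Gamma_i$ into the unitary group of $\prod_\omega M^{(n)}$. They agree on $\Lambda$, where both are represented by $r^1_gr^2_gu_g\in P$. They therefore extend to a homomorphism $\theta$ of $\Gamma$, and $\theta(g)$ has degree $g$. Proposition \ref{lift} gives degree preserving maps $\Phi_n:\rL(\Gamma)\to M^{(n)}$ with $\lim_\omega\|\Phi_n(u_g)\|_2=1$.

\medskip\noindent{\it Step 2: rigidity.}
By \cite[Propositions 4.1 and 5.1]{Po06a}, normal trace preserving u.c.p. maps on $\rL(\Gamma)$ that tend to the identity pointwise in $\|\cdot\|_2$ do so uniformly on the unit ball of $\rL(\Sigma)$. Apply this to the maps $\Phi_n^*\Theta_t\Phi_n$, choosing first $n$ and then $t$. With $\eps=10^{-3}$, we obtain $M=M^{(n)}$, $\Phi=\Phi_n$ and $t<1$ such that
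\begin{equation}\label{uniform}
\|\Phi(u)\|_2^2\geq\langle\Theta_t(\Phi(u)),\Phi(u)\rangle\geq1-\eps\quad\text{for all }u\in\cU(\rL(\Sigma)).
\end{equation}

Let $(\cH,\xi)$ be the pointed $\rL(\Gamma)$-$M$-bimodule of $\Phi$, as in the proof of Proposition \ref{lift}. Let $\mathcal M$ be the commutant of the right action of $M$, with its canonical semifinite trace. Let $p_0\in\mathcal M$ be the projection onto $\overline{\xi M}$. Then $p_0\mathcal Mp_0=M$ and $p_0up_0=\Phi(u)$. By \eqref{uniform}, $\|up_0u^*-p_0\|_2\leq\sqrt{2\eps}$ for all $u\in\cU(\rL(\Sigma))$.

The element of minimal norm in the closed convex hull of these conjugates of $p_0$ commutes with $\rL(\Sigma)$. Its spectral projection $p$ for $[\frac12,1]$ is a nearest projection to it, so $\|p-p_0\|_2\leq2\sqrt{2\eps}$. After cutting $p$ by a central projection close to $1$, we may assume that $\|p-p_0\|_2\leq3\sqrt{2\eps}$ and that $(p\vee p_0)\cH$ is a finitely generated $M$-module. Embed this module in $\rL^2(M)^{\oplus d}$ so that $p_0\cH$ is the first summand.

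Then $\rho(u)=up$ is a normal $*$-homomorphism from $\rL(\Sigma)$ to $p\M_d(M)p$. With the non-normalized trace on $\M_d(M)$, we have $\|\rho(u)-e_{11}\otimes\Phi(u)\|_2\leq6\sqrt{2\eps}$ for all unitaries $u\in\rL(\Sigma)$. Hence \eqref{uniform} gives
$$\langle(\mathrm{id}\otimes\Theta_t)(\rho(u)),\rho(u)\rangle^{1/2}\geq\sqrt{1-\eps}-6\sqrt{2\eps}>\tfrac12.$$
So Theorem \ref{IPP} applies to $N=\rho(\rL(\Sigma))$ inside $\M_d(M)=\M_d(M_1)*_{\M_d(P)}\M_d(M_2)$.

\medskip\noindent{\it Step 3: the contradiction.}
Let $(\eta,\eta')_M\in\rL^1(M)$ denote the inner product on the right module $\cH$, linear in $\eta'$. It satisfies $\|(\eta,\eta')_M\|_1\leq\|\eta\|\|\eta'\|$. We claim that
$$\|E_{M_i}((\eta,u_{g_k}\eta')_M)\|_1\to0\quad\text{for all }\eta,\eta'\in\cH\text{ and }i=1,2.$$
By density, it suffices to consider $\eta=u_a^*\xi y^*$ and $\eta'=u_b\xi z$, with $a,b\in\Gamma$ and $y,z\in M$ homogeneous. Then $(\eta,u_{g_k}\eta')_M=y\Phi(u_{ag_kb})z$ is bounded in norm and has degree $a'g_kb'$ for fixed $a',b'\in\Gamma$. The claim follows from \eqref{small} and \eqref{expect}.

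For $y,z\in\M_d(M)$, each matrix entry of $y\rho(u_{g_k})z$ has the form $(\eta,u_{g_k}\eta')_M$ and is bounded in norm. Therefore $\|E_{\M_d(M_i)}(y\rho(u_{g_k})z)\|_2\to0$ for both $i=1$ and $i=2$. This contradicts Theorem \ref{IPP}.
\end{proof}

\subsection{Proof of Theorem \ref{F}}
We must show that $\Sigma$ is virtually rigid in a vertex stabilizer. The LP passes to subgroups. So whenever $\Sigma$ is virtually rigid in $H<\Gamma$, we may replace $\Gamma$ by $H$ and $\Sigma$ by the corresponding subgroup of $H$. By Lemma \ref{coamen}, we may thus assume that $\Gamma$ is finitely generated. After passing to an invariant subtree, $\Gamma$ is then the fundamental group of a finite graph of groups.

If this graph is a tree, we apply Proposition \ref{amalgam} repeatedly. In general, we argue by induction on the number of edges outside a spanning tree. Removing one such edge exhibits $\Gamma$ as an HNN extension, with stable letter $t$, of the fundamental group $H$ of the remaining graph.

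The kernel of the natural map $\Gamma\to\Z$ is the increasing union of the groups $H_n=\langle t^jHt^{-j}:|j|\leq n\rangle$. Hence $\bigoplus_n\ell^2(\Gamma/H_n)$ has almost invariant vectors. By Lemma \ref{coamen}, $\Sigma$ is virtually rigid in some $H_n$. This is the fundamental group of a finite segment of groups whose vertex groups are conjugates of $H$. By the case of a tree, $\Sigma$ is virtually rigid in $H$, and the induction hypothesis applies.\hfill$\blacksquare$

\subsection{Proof of Corollary \ref{G}}
Consider the class of groups that either fail the LP or have no infinite subgroup with relative property (T). It contains the groups with the Haagerup property. By (L3) and Theorem \ref{F}, it contains every group acting on a tree with vertex stabilizers in the class. By (L3) and Lemma \ref{coamen}, it contains every group having a normal subgroup in the class with amenable quotient. Hence it contains $\mathcal T$.\hfill$\blacksquare$

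\end{document}
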